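\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bbC{\mathbb{C}}
\newcommand\bbP{\mathbb{P}}
\newcommand\cH{L^2\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\osc{\operatorname{osc}}
\newcommand\rmax{\operatorname{rmax}}
\newcommand\vol{\operatorname{vol}}

\title[Hodge cohomology of affine varieties]{Hodge cohomology of complete K\"ahler metrics on affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For fibred boundary metrics and their generalizations, the space of $L^2$ harmonic forms has been computed from a model for the metric at infinity. We compute it for complete K\"ahler metrics on smooth affine varieties with no such model, assuming only a growth condition on K\"ahler potentials. The $L^2$ harmonic forms lie in the middle degree and represent the image of compactly supported cohomology in ordinary cohomology. The result applies to every smooth affine variety with its Euclidean metric. It also applies to every complete Calabi--Yau manifold of maximal volume growth with $dd^c$-exact K\"ahler form, however singular its tangent cone. The main tool is an estimate on compact K\"ahler manifolds: the reciprocals of the positive eigenvalues of the Hodge Laplacian are Lipschitz functions of the K\"ahler potential in the uniform norm.
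\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a closed Riemannian manifold, each de Rham class contains exactly one harmonic form. On a complete noncompact manifold $M$, the space $\cH^k(M)$ of square integrable harmonic $k$-forms, known as the Hodge cohomology, depends on the geometry at infinity, and it has been computed one geometry at a time. There are theorems for cylindrical ends \cite{APS}, for metrics of Poincar\'e type \cite{Zucker, CKS, Saper}, for conformally compact metrics \cite{Mazzeo}, for the fibred boundary and fibred cusp metrics treated by Hausel, Hunsicker and Mazzeo \cite{HHM}, and for their foliated versions, treated by Gell-Redman and Rochon \cite{GRR}. More recently, Carron \cite{Carron1}, Kottke and Rochon \cite{KR}, and Dimakis and Rochon \cite{DR} have dealt with certain quasi-asymptotically conical and quasi-fibred boundary metrics. Each of these works starts from a precise model for the metric near infinity.

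Much less is known without a model. Every class in
\begin{equation}\label{eq:image}
  \Im\big(H^k_c(M)\longrightarrow H^k(M)\big)
\end{equation}
has an $L^2$ harmonic representative \cite{Anderson, SS}, and $S$-duality predicts that there are no other $L^2$ harmonic forms on several hyperk\"ahler moduli spaces \cite{SS, VW}. If $M$ is K\"ahler and the K\"ahler form has a primitive of linear growth, then $\cH^k(M)$ vanishes outside the middle degree \cite{Gromov, JZ, Hitchin, McNeal}. That hypothesis does not even imply finite dimensionality in the middle degree, as the Poincar\'e disc shows. Meanwhile, many complete Calabi--Yau metrics with singular tangent cones at infinity have been found \cite{Li, CR, Sz1}, and no model at infinity is available for a general one.

The aim of this paper is to determine the Hodge cohomology, middle degree included, for a large class of complete K\"ahler metrics whose asymptotic geometry is not known. The hypothesis concerns only the size of K\"ahler potentials. Nothing is assumed about curvature, injectivity radius or tangent cones.

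Cohomology has complex coefficients, and $d^c=i(\bar\partial-\partial)$. On a complete K\"ahler manifold $(M,\omega)$, we write $r$ for the distance to a base point and $B_R=\{r<R\}$. Now let $M\subset\bbC^N$ be a smooth connected affine variety of dimension $n\ge1$, and set
\begin{equation}\label{eq:ell}
  \ell=\log(e+|z|^2),\qquad T(R)=\sup_{B_R}\ell .
\end{equation}
Fix a closed real $(1,1)$-form $\theta$ that extends smoothly to some smooth projective compactification of $M$. In most applications $\theta=0$. Let $K(R)$ be the infimum of the numbers $K\ge T(R)$ for which there is a function $\psi\in C^\infty(M)$ with
\begin{equation}\label{eq:psi}
  \theta+dd^c\psi=\omega \ \text{ on } B_R,\qquad
  \theta+dd^c\psi\ge0\ \text{ on } M,\qquad
  |\psi|\le K\Big(1+\frac{\ell}{T(R)}\Big).
\end{equation}
We put $K(R)=\infty$ if there is no such function. Thus $K(R)$ measures the cost of continuing a potential on $B_R$ to a global potential of logarithmic growth.

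Let $W_kH^k(M)$ denote the image of $H^k(X)\to H^k(M)$, where $X$ is any smooth projective compactification. It is the part of lowest weight in the mixed Hodge structure of Deligne \cite{Deligne}, and it carries a pure Hodge structure.

\begin{theorem}\label{thm:main}
Let $\omega$ be a complete K\"ahler metric on a smooth affine variety $M$ of dimension $n$. Suppose that
\begin{equation}\label{eq:series}
  \sum_{j\ge1}\frac{4^j}{K(2^j)}=\infty ,
\end{equation}
as is the case if $K(R)=O(R^2\log R)$. Then $\cH^k(M,\omega)=0$ for $k\ne n$, and taking de Rham classes gives an isomorphism
\[
  \cH^n(M,\omega)\longrightarrow \Im\big(H^n_c(M)\to H^n(M)\big)=W_nH^n(M).
\]
It maps the harmonic forms of type $(p,q)$ onto the $(p,q)$ part of $W_nH^n(M)$.
\end{theorem}

There are two main classes of metrics to which this applies. We say that $M$ has \textbf{maximal volume growth} if $\vol(B_R)\ge cR^{2n}$ for some $c>0$.

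\begin{theorem}\label{thm:CY}
Let $(M,\omega)$ be a complete Ricci-flat K\"ahler manifold of complex dimension $n$ and maximal volume growth, and suppose that $\omega$ is $dd^c$-exact. Then $\cH^k(M,\omega)=0$ for $k\neq n$, and
\[
  \cH^n(M,\omega)\cong\Im\big(H^n_c(M)\to H^n(M)\big).
\]
\end{theorem}

Exactness is automatic if $M$ is Stein and $H^2(M)=0$. In particular, no complete Calabi--Yau metric of maximal volume growth on $\bbC^n$ has a nonzero $L^2$ harmonic form. This covers the metrics of \cite{Li, CR, Sz1}. The volume hypothesis cannot be dropped, because of the Taub--NUT metric on $\bbC^2$.

\begin{theorem}\label{thm:euclid}
The conclusions of Theorem~\ref{thm:main} hold for every smooth affine variety $M\subset\bbC^N$ with the metric induced from $\bbC^N$.
\end{theorem}

This is a counterpart at infinity of the question of Cheeger, Goresky and MacPherson \cite{CGM} on the Fubini--Study metric of a singular projective variety. When the projective closure of $M$ is smooth and transverse to the hyperplane at infinity, the metric is asymptotically conical and the dimensions can be read from \cite{HHM}. Theorem~\ref{thm:euclid} places no condition on the closure. It shows that the Hodge cohomology does not depend on the embedding, although the quasi-isometry class of the metric does.

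As in \cite{HHM, GRR}, there is a companion statement for metrics with cusps, and there the answer is the cohomology of a compactification.

\begin{theorem}\label{thm:cusp}
Let $(X,\omega_X)$ be a compact connected K\"ahler manifold. Let $\omega=\omega_X+dd^c\varphi$ be a complete K\"ahler metric on a connected open set $M\subset X$, where $\varphi$ tends to $-\infty$ at $X\setminus M$. If
\[
  \sum_{j\ge1}\frac{4^j}{1+\sup_{B_{2^j}}|\varphi|}=\infty,
\]
then $\dim\cH^k(M,\omega)\le\dim H^k(X)$ for all $k$. If moreover $\omega\ge c\,\omega_X$ for some $c>0$, then restriction followed by orthogonal projection is an isomorphism $H^k(X)\to\cH^k(M,\omega)$.
\end{theorem}

We record two further consequences. The first concerns metrics of slower volume growth, such as those of Tian and Yau \cite{TY}. The second contains the theorem of Kottke and Rochon \cite{KR} on the Hilbert scheme of points on $\bbC^2$, whose metric has maximal volume growth by \cite{Carron2}.

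\begin{corollary}\label{cor:power}
Let $\omega=\theta+dd^c\varphi$ be a complete K\"ahler metric on a smooth affine variety. Suppose that there are $\beta\ge1$ and $C>0$ such that, outside a compact set,
\[
  C^{-1}\ell^\beta\le r^2\le C\ell^\beta,\qquad |\varphi|\le Cr^2 .
\]
Then the conclusions of Theorem~\ref{thm:main} hold.
\end{corollary}

\begin{corollary}\label{cor:HK}
Let $M$ be a complete hyperk\"ahler manifold of maximal volume growth. Suppose that $M$ has an isometric circle action which is Hamiltonian for one of the three K\"ahler forms and rotates the other two. Then $\cH^k(M)$ is isomorphic to \eqref{eq:image} for every $k$.
\end{corollary}

All of these results come from one estimate on compact manifolds. Write $\osc\varphi=\sup\varphi-\inf\varphi$.

\begin{theorem}\label{thm:eig}
Let $\omega$ and $\omega'=\omega+dd^c\varphi$ be K\"ahler forms on a compact complex manifold of dimension $n$. For every $k$ and $m$, the $m$-th positive eigenvalues of the two Hodge Laplacians on $k$-forms satisfy
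\[
  \left|\frac1{\lambda_m(\omega')}-\frac1{\lambda_m(\omega)}\right|\le 4(n+1)\osc\varphi .
\]
\end{theorem}

For functions, the first variation of an eigenvalue within a K\"ahler class was computed by Apostolov, Jakobson and Kokarev \cite{AJK}, and eigenvalue bounds without curvature assumptions were obtained by Guo, Phong, Song and Sturm \cite{GPSS}. The point of Theorem~\ref{thm:eig} is that it holds for forms of every degree and involves no derivative of $\varphi$.

Our route differs from that of \cite{HHM, GRR, KR}, which passes through weighted cohomology and a parametrix. In Section~\ref{sec:compact}, we close up the ball $B_R$ to a K\"ahler metric on a fixed projective manifold $X$, using a potential of size $K(R)$. In Section~\ref{sec:gap}, we prove Theorem~\ref{thm:eig} and deduce that this metric has a spectral gap of order at least $1/K(R)$. In Section~\ref{sec:forms}, the gap is used to approximate $L^2$ harmonic forms on $M$ by harmonic forms on $X$. The theorems are then proved in Section~\ref{sec:proofs} by counting dimensions, and Section~\ref{sec:examples} contains examples. For Theorem~\ref{thm:CY}, we use the theory of Donaldson and Sun \cite{DS1, DS2} as a black box to verify \eqref{eq:series}.

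\section{Affine varieties and their compactifications}\label{sec:compact}

In this section, $M$, $\omega$ and $\theta$ are as in the definition of $K(R)$. The notation $a\lesssim b$ means that $a\le Cb$, with $C$ independent of the parameters $R$ and $\delta$ used below.

\begin{lemma}\label{lem:X}
There is a smooth projective compactification $X$ of $M$, to which $\theta$ extends smoothly, with the following properties.
\begin{enumerate}
\item[(i)] $X\setminus M$ is a simple normal crossing divisor, with components $D_i$.
\item[(ii)] There are Hermitian metrics on the bundles $\mathcal O(D_i)$ and positive integers $a_i$ such that, if $s_i$ is the section defining $D_i$ and
\[
  \rho_i=-\log|s_i|^2,\qquad \rho=\sum a_i\rho_i,
\]
then $\rho_i\ge1$ and $dd^c\rho$ extends to a K\"ahler form $\omega_X$ on $X$.
\item[(iii)] $C_0^{-1}\ell\le\rho\le C_0\ell$ for some $C_0\geq 1$.
\end{enumerate}
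\end{lemma}

\begin{proof}
Let $\overline M$ be the closure of $M$ in $\bbP^N$, and let $H$ be the hyperplane at infinity. By Hironaka's theorem, a sequence of blow-ups with centres over $H$ gives a map $\mu\colon X\to\overline M$ such that $X$ is smooth, satisfies (i), and dominates a compactification to which $\theta$ extends. There is an effective divisor $E$ supported in $X\setminus M$ such that $-E$ is $\mu$-ample. Write $\mu^*H=\sum b_iD_i$, so that every $b_i$ is positive. For large $m$, the divisor $m\mu^*H-E=\sum a_iD_i$ is ample and has positive coefficients. This gives (ii). Finally, $\ell-\sum b_i\rho_i$ is bounded, which gives (iii).
\end{proof}

We fix such an $X$. We write $\Theta_i$ for the smooth extension of $dd^c\rho_i$ to $X$, and we set
\[
  N^k=\ker\big(H^k(X)\to H^k(M)\big).
\]
Thus $W_kH^k(M)\cong H^k(X)/N^k$. The following facts are standard.

\begin{lemma}\label{lem:top}
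The space $N^k$ is spanned by the images of the Gysin maps $H^{k-2}(D_i)\to H^k(X)$. Moreover, $W_kH^k(M)=0$ for $k>n$, and
\[
  W_nH^n(M)=\Im\big(H^n_c(M)\to H^n(M)\big).
\]
\end{lemma}

\begin{proof}
The first statement follows from the degeneration of the weight spectral sequence \cite[\S3.2]{Deligne}. The second holds because an affine manifold has no cohomology above its complex dimension.

For the third, let $P$ be the image of $H^n_c(M)$ in $H^n(X)$. By Poincar\'e duality, $P$ is the annihilator of $N^n$ for the intersection form. In particular it is a Hodge substructure. Since $\omega_X$ is exact on $M$, the classes in $P$ are primitive. The Hodge--Riemann relations then show that the intersection form is nondegenerate on $P$. Hence $H^n(X)=P\oplus N^n$, and $P$ maps onto $W_nH^n(M)$.
\end{proof}

We will glue potentials with a regularized maximum \cite[I.5.18]{Demailly}. This is a smooth convex function $\rmax(s,t)$ which is nondecreasing in each variable, satisfies $\rmax(s+c,t+c)=\rmax(s,t)+c$, and equals $\max(s,t)$ when $|s-t|\ge1$. For smooth functions $u$ and $v$, we have at each point
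\begin{equation}\label{eq:rmax}
  \theta+dd^c\rmax(u,v)\ge \tau(\theta+dd^cu)+(1-\tau)(\theta+dd^cv)\quad\text{for some }\tau\in[0,1].
\end{equation}

The next proposition closes up the ball $B_R$. The last property will prevent classes that vanish on $M$ from contributing to the Hodge cohomology. To obtain it, we inflate a thin tube around each $D_i$ until its normal discs have a definite area.

\begin{proposition}\label{prop:close}
There are constants $R_0$ and $C$, and a compact set $\cK$ of smooth K\"ahler forms on $X$, such that the following holds. If $R\ge R_0$ and $K(R)<\infty$, then there are a number $A>0$ and K\"ahler forms $\omega_{R,\delta}$ on $X$, for $0<\delta<1$, with these properties.
\begin{enumerate}
\item[(i)] As $\delta\to0$, $\omega_{R,\delta}$ converges smoothly to $\omega$ on compact subsets of $B_R$.
\item[(ii)] $A^{-1}\omega_{R,\delta}=\overline\omega+dd^cf$, where $\overline\omega\in\cK$ and $A(1+\osc f)\le CK(R)$.
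\item[(iii)] Every class $a\in N^k$ has a closed representative $\gamma$ that vanishes on $B_R$ and satisfies $\|\gamma\|\le C\|h_a\|$. Here $h_a$ is the harmonic representative of $a$, and both $h_a$ and the $L^2$ norms refer to $\omega_{R,\delta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $T=T(R)$, and choose $\psi$ as in \eqref{eq:psi} with $T\le K\le2K(R)$. Put $b=C_0+3$. Fix $c\ge 2C_0+2$ so large that $\pm\theta\le\frac c4\omega_X$. Fix $\kappa>0$ so small that $\pm\kappa\sum t_i\Theta_i\le\frac14\omega_X$ whenever $t_i\in[0,1]$. Set
\[
  A=\frac{cK}{T}\ge c,\qquad \psi'=A(\rho-bT),\qquad \Psi=\rmax(\psi,\psi').
\]
On $B_R$, we have $\rho\le C_0T$ and $\psi\ge-2K$, so $\psi'\le-3K\le\psi-1$. On the set $U=\{\rho\ge2bT\}$, which we take to include $X\setminus M$, we have
\[
  \psi'\ge\frac{cK\rho}{2T}\ge(C_0+1)\frac{K\rho}{T}\ge\psi+1 .
\]
Therefore $\Psi=\psi$ on $B_R$ and $\Psi=\psi'$ on $U$. The difference $\Psi-\psi'$ extends by zero to a smooth function on $X$, and $|\Psi-\psi'|\lesssim K$. By \eqref{eq:rmax}, the form $\theta+dd^c\Psi$ is semipositive. It extends to $X$ and equals $\theta+A\omega_X$ on $U$.

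To build the tubes, let $g(t)=\rmax(t,0)$ and define
\[
  f_i=g\big((2b+1)T-\rho_i\big),\qquad \tau_i=\Theta_i+dd^cf_i .
\]
The function $f_i$ is smooth on $X$, since it vanishes near $D_i$, and $|f_i|\lesssim T$. With $g'$ and $g''$ evaluated at $(2b+1)T-\rho_i$, we have
\begin{equation}\label{eq:tau}
  \tau_i=(1-g')\,\Theta_i+g''\,d\rho_i\wedge d^c\rho_i .
\end{equation}
Thus $\tau_i$ is supported in $U_i=\{\rho_i\ge(2b+1)T-1\}$, which is contained in $U$. Now set
\[
  \omega_{R,\delta}=(1-\delta)(\theta+dd^c\Psi)+\delta(\theta+A\omega_X)+\kappa A\sum\tau_i .
\]
Outside $U$ the last term vanishes, so this form is positive there and satisfies (i). On $U$, our choices of $c$ and $\kappa$ give
\begin{equation}\label{eq:lower}
  A^{-1}\omega_{R,\delta}=A^{-1}\theta+\omega_X+\kappa\sum\tau_i\ \ge\ \tfrac12\omega_X+\kappa\sum g''\,d\rho_i\wedge d^c\rho_i .
\end{equation}
Hence $\omega_{R,\delta}$ is K\"ahler. Property (ii) holds with
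\[
  \overline\omega=A^{-1}\theta+\omega_X+\kappa\sum\Theta_i,\qquad
  f=(1-\delta)A^{-1}(\Psi-\psi')+\kappa\sum f_i .
\]
Indeed $|f|\lesssim T$ and $AT=cK$, and we can take $\cK=\{t\theta+\omega_X+\kappa\sum\Theta_i : 0\le t\le 1/c\}$.

It remains to prove (iii). The inequality is invariant under scaling, so we work with the metric $A^{-1}\omega_{R,\delta}$. Fix smooth retractions $\pi_i$ of tubular neighbourhoods of the $D_i$ onto the $D_i$. Since $T(R)\to\infty$, we can choose $R_0$ so that $U_i$ lies in a fixed compact subset of the domain of $\pi_i$. By the Poincar\'e--Lelong formula, $\tau_i$ differs from a fixed positive multiple of the current of integration on $D_i$ by $dd^c$ of an integrable function supported in $U_i$. So $\tau_i$ represents that multiple of the Thom class of $D_i$.

By Lemma~\ref{lem:top}, $N^k$ therefore has a basis, independent of $R$, whose elements are represented by forms
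\[
  \tau_i\wedge\pi_i^*\eta ,
\]
where $\eta$ is a fixed closed form on $D_i$. These forms vanish on $B_R$. By \eqref{eq:tau} and \eqref{eq:lower}, both $\tau_i$ and $\pi_i^*\eta$ have uniformly bounded pointwise norm on $U_i$. The volume of $X$ depends only on the class of $\overline\omega$, so it is bounded as well. Thus our representatives have uniformly bounded $L^2$ norm.

On the other hand, the Lefschetz decomposition and the Hodge--Riemann relations show that the norm $a\mapsto\|h_a\|$ on $H^k(X)$ depends only on the K\"ahler class, and does so continuously. As $\cK$ is compact, this norm is uniformly equivalent to a fixed one. Taking linear combinations of the representatives above proves (iii).
\end{proof}

\section{From K\"ahler potentials to spectral gaps}\label{sec:gap}

Let $X$ now be any compact complex manifold of dimension $n$, with a K\"ahler form $\omega$. Let $L$ be exterior multiplication by $\omega$, and let $\Lambda$ be its adjoint. The K\"ahler identities imply that $L$, $\Lambda$, $d$, $d^c$, $d^*$ and $d^{c*}$ all commute with the Hodge Laplacian $\Delta$, and that
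\[
  \Delta=dd^*+d^*d=d^cd^{c*}+d^{c*}d^c .
\]
Write $E_\lambda$ for the $\lambda$-eigenspace of $\Delta$, in all degrees together. It is preserved by the six operators, and the last four have norm at most $\sqrt\lambda$ on it. The representation theory of $\mathfrak{sl}_2$ shows that $L$ and $\Lambda$ have norm at most $(n+1)/2$.

\begin{lemma}\label{lem:ddc}
If $\varphi$ is a smooth real function and $u,v\in E_\lambda$, then
\[
  |\langle dd^c\varphi\wedge u,v\rangle|\le4\lambda\,\|\varphi\|_\infty\|u\|\,\|v\| .
\]
\end{lemma}

\begin{proof}
The Leibniz rule gives
\[
  dd^c\varphi\wedge u=dd^c(\varphi u)-d(\varphi\,d^cu)+d^c(\varphi\,du)-\varphi\,d^cdu .
\]
Consequently,
\[
  \langle dd^c\varphi\wedge u,v\rangle
  =\langle\varphi u,d^{c*}d^*v\rangle-\langle\varphi\,d^cu,d^*v\rangle
  +\langle\varphi\,du,d^{c*}v\rangle-\langle\varphi\,d^cdu,v\rangle .
\]
Each of the four terms is at most $\lambda\|\varphi\|_\infty\|u\|\,\|v\|$ in absolute value.
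\end{proof}

\begin{lemma}\label{lem:norm}
Let $\|\cdot\|_t$ be the $L^2$ norm for $\omega+t\,dd^c\varphi$. For a fixed form $v$, put $q(v)=\frac{d}{dt}\big|_{t=0}\|v\|_t^2$. If $v\in E_\lambda$, then
\[
  |q(v)|\le4(n+1)\,\lambda\,\|\varphi\|_\infty\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\sigma=dd^c\varphi$. At a given point, choose coordinates in which $\omega=\sum\omega_j$ and $\sigma=\sum\sigma_j\omega_j$, where $\omega_j=\frac i2dz_j\wedge d\bar z_j$. The forms $dz_I\wedge d\bar z_J$ are orthogonal at this point for every $t$. The logarithmic derivative at $t=0$ of $|dz_I\wedge d\bar z_J|_t^2\,dV_t$ is
\[
  \sum_{j=1}^n\sigma_j-\sum_{j\in I}\sigma_j-\sum_{j\in J}\sigma_j .
\]
This number is also the eigenvalue of the commutator $[\Lambda,\sigma\wedge\cdot\,]$ on $dz_I\wedge d\bar z_J$. Hence, for every form $v$,
\[
  q(v)=\langle\sigma\wedge v,Lv\rangle-\langle\sigma\wedge\Lambda v,v\rangle .
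\]
If $v\in E_\lambda$, then $Lv$ and $\Lambda v$ lie in $E_\lambda$ too, and Lemma~\ref{lem:ddc} applies to both terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eig}]
After adding a constant to $\varphi$, we may assume that $\|\varphi\|_\infty=\frac12\osc\varphi$. The forms $\omega_t=\omega+t\,dd^c\varphi$ are K\"ahler for $t\in[0,1]$, and their Hodge Laplacians depend analytically on $t$. By the theorem of Rellich and Kato \cite[Theorem~VII.3.9]{Kato}, the spectrum on $k$-forms consists of analytic branches $\lambda(t)$ with analytic eigenforms $v_t$. The dimension of the kernel is constant, so a branch that is not identically zero is everywhere positive.

Consider a positive branch. If $d_t^*v_t$ vanishes identically, put $u_t=v_t$. Otherwise put $u_t=d_t^*v_t$. In both cases $d_t^*du_t=\lambda(t)u_t$, and $u_t\neq0$ for all but finitely many $t$. Differentiate the identity $\|du_t\|_t^2=\lambda(t)\|u_t\|_t^2$. The terms containing $\dot u_t$ cancel by the eigenvalue equation, and we are left with
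\[
  \dot\lambda\,\|u_t\|_t^2=q_t(du_t)-\lambda\,q_t(u_t),
\]
where $q_t$ is the quadratic form of Lemma~\ref{lem:norm} for $\omega_t$. Both $u_t$ and $du_t$ are eigenforms with eigenvalue $\lambda$, and $\|du_t\|^2_t=\lambda\|u_t\|^2_t$. The lemma therefore gives $|\dot\lambda|\le8(n+1)\lambda^2\|\varphi\|_\infty$, that is,
\[
  \Big|\frac d{dt}\,\frac1{\lambda(t)}\Big|\le4(n+1)\osc\varphi .
\]
So the reciprocal of every positive branch changes by at most $4(n+1)\osc\varphi$ between $t=0$ and $t=1$. The same is then true of the $m$-th largest of these reciprocals.
\end{proof}

We write $\lambda_*(\omega)$ for the smallest positive eigenvalue of $\Delta$ on forms of all degrees.

\begin{corollary}\label{cor:gap}
The metrics of Proposition~\ref{prop:close} satisfy $\lambda_*(\omega_{R,\delta})^{-1}\lesssim K(R)$.
\end{corollary}

\begin{proof}
The function $\lambda_*$ is continuous and positive on the compact set $\cK$. By Theorem~\ref{thm:eig} and Proposition~\ref{prop:close}(ii),
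\[
  \lambda_*(\omega_{R,\delta})^{-1}=A\,\lambda_*(\overline\omega+dd^cf)^{-1}\lesssim A(1+\osc f)\lesssim K(R). \qedhere
\]
\end{proof}

\section{From spectral gaps to $L^2$ harmonic forms}\label{sec:forms}

Cutting off a harmonic form at distance $R$ produces an error whose squared norm is $R^{-2}$ times the mass of the form in an annulus. These masses are summable over dyadic annuli. As in the classical criteria for parabolicity, this allows us to use spectral gaps somewhat smaller than $R^{-2}$.

\begin{proposition}\label{prop:approx}
Let $(M,\omega)$ be a complete K\"ahler manifold which is an open subset of a compact complex manifold $X$. Suppose that, for each $j$ in a set $J$ of positive integers, there are K\"ahler forms $\omega_{j,\delta}$ on $X$ converging smoothly to $\omega$ on compact subsets of $B_{2^j}$ as $\delta\to0$. Suppose also that
\[
  \lambda_*(\omega_{j,\delta})^{-1}\le K_j,\qquad \sum_{j\in J}\frac{4^j}{K_j}=\infty .
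\]
Let $E\subset\cH^k(M,\omega)$ be a finite dimensional subspace. Then there are sequences $j_\nu\to\infty$, $\delta_\nu\to0$ and $\epsilon_\nu\to0$, and functions $\chi_\nu\in C_c^\infty(B_{2^{j_\nu}})$, with the following property. For $\alpha\in E$, let $h_\nu(\alpha)$ be the harmonic projection of $\chi_\nu\alpha$ on $(X,\omega_{j_\nu,\delta_\nu})$, and let $\|\cdot\|_\nu$ be the $L^2$ norm of that manifold. Then
\begin{equation}\label{eq:approx}
  \|h_\nu(\alpha)-\chi_\nu\alpha\|_\nu\le\epsilon_\nu\|\alpha\|,\qquad
  \|h_\nu(\alpha)\|_\nu\ge(1-\epsilon_\nu)\|\alpha\| ,
\end{equation}
and $h_\nu(\alpha)\to\alpha$ in $L^2_{\mathrm{loc}}(M)$.
\end{proposition}

\begin{proof}
Let $\alpha_1,\dots,\alpha_m$ be an orthonormal basis of $E$, and put
\[
  e_j=\sum_{l=1}^m\int_{B_{2^j}\setminus B_{2^{j-1}}}|\alpha_l|^2 .
\]
Since $\sum e_j<\infty$ and $\sum4^j/K_j=\infty$, there is a sequence $j_\nu\to\infty$ in $J$ along which $4^{-j}K_je_j\to0$.

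For $j=j_\nu$, choose $\chi_\nu\in C^\infty_c(B_{2^j})$ with values in $[0,1]$, equal to $1$ on $B_{2^{j-1}}$, and satisfying $|d\chi_\nu|\le 2^{2-j}$. Since $M$ is complete, each $\alpha\in E$ is closed and coclosed. So, for the metric $\omega$,
\[
  \|(d+d^*)(\chi_\nu\alpha)\|^2=\int_M|d\chi_\nu|^2|\alpha|^2\le16\cdot4^{-j}e_j\|\alpha\|^2 .
\]
The forms $\chi_\nu\alpha$ span a finite dimensional space of smooth forms with support in a fixed compact subset of $B_{2^j}$. We can therefore choose $\delta_\nu$ so small that $\omega_{j,\delta_\nu}$ is within a factor $1+1/\nu$ of $\omega$ on the support of $\chi_\nu$, and that, for the metric $\omega_{j,\delta_\nu}$,
\[
  K_j\|(d+d^*)(\chi_\nu\alpha)\|_\nu^2\le\big(16\cdot4^{-j}K_je_j+1/\nu\big)\|\alpha\|^2
  \quad\text{for all }\alpha\in E .
\]
By the spectral theorem on $X$, the left side is at least $\|\chi_\nu\alpha-h_\nu(\alpha)\|_\nu^2$. This gives the first inequality in \eqref{eq:approx} and the local convergence. The second inequality follows, after enlarging $\epsilon_\nu$, because $\|\chi_\nu\alpha\|_\nu\to\|\alpha\|$ uniformly on the unit sphere of $E$.
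\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

We use the Kodaira decomposition on a complete manifold: a closed $L^2$ form is the sum of an $L^2$ harmonic form and an $L^2$ limit of differentials of compactly supported forms.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:gap} and \eqref{eq:series}, Proposition~\ref{prop:approx} applies to the metrics $\omega_{2^j,\delta}$ of Proposition~\ref{prop:close}. Let $E\subset\cH^k(M,\omega)$ be finite dimensional. We claim that, for large $\nu$, the linear map
\[
  E\longrightarrow H^k(X)/N^k,\qquad \alpha\longmapsto[h_\nu(\alpha)],
\]
is injective.

Suppose that $h=h_\nu(\alpha)$ represents a class in $N^k$, and let $\gamma$ be the representative of this class given by Proposition~\ref{prop:close}(iii). The harmonic form $h$ is orthogonal to the exact form $\gamma-h$, and $\gamma$ vanishes on the support of $\chi_\nu$. Hence
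\[
  \|h\|_\nu^2=\langle h,\gamma\rangle_\nu=\langle h-\chi_\nu\alpha,\gamma\rangle_\nu\le C\epsilon_\nu\|\alpha\|\,\|h\|_\nu .
\]
With \eqref{eq:approx}, this gives $(1-\epsilon_\nu)\|\alpha\|\le C\epsilon_\nu\|\alpha\|$. For large $\nu$ we conclude that $\alpha=0$, which proves the claim.

Since $E$ was arbitrary, we have shown that
\begin{equation}\label{eq:bound}
  \dim\cH^k(M,\omega)\le\dim W_kH^k(M)\qquad\text{for all }k .
\end{equation}
By Lemma~\ref{lem:top}, it follows that $\cH^k(M,\omega)=0$ for $k>n$. The Hodge star then gives the same for $k<n$.

Now let $\gamma$ be a closed compactly supported $n$-form, and let $\alpha$ be its harmonic part in the Kodaira decomposition. Then $\gamma-\alpha$ pairs to zero with every closed compactly supported $n$-form, so it is exact by Poincar\'e duality. Thus the image of $\cH^n(M,\omega)\to H^n(M)$ contains the image of $H_c^n(M)$, which is $W_nH^n(M)$ by Lemma~\ref{lem:top}. By \eqref{eq:bound}, this map is an isomorphism onto $W_nH^n(M)$.

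Finally, since $\omega$ is complete and K\"ahler, $\cH^n(M,\omega)$ is the direct sum of its subspaces of pure type. If $\alpha$ has type $(p,q)$, then so does $h_\nu(\alpha)$. The local convergence $h_\nu(\alpha)\to\alpha$ implies convergence of the classes in the finite dimensional space $H^n(M)$. Hence $[\alpha]$ lies in the image of $H^{p,q}(X)$, which is the $(p,q)$ part of $W_nH^n(M)$.
\end{proof}

The next three proofs consist of estimating $K(R)$. Note that if a function $\psi$ satisfies the first two conditions in \eqref{eq:psi} and $|\psi|\lesssim R^2\ell$, then
\begin{equation}\label{eq:K}
  K(R)\lesssim R^2\,T(R).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
The induced metric $\omega=\frac14dd^c|z|^2$ is complete because $M$ is closed. After a translation, we may take the origin as base point. Then $B_R\subset\{|z|<R\}$, and $T(R)\lesssim\log R$ for $R\ge2$. Let $F$ be a smooth convex increasing function such that $F(t)=e^t$ for $t\le0$ and $F$ is affine for $t\ge1$. The function
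\[
  \psi=\tfrac14R^2F\big(\log(|z|^2/R^2)\big)
\]
is smooth and plurisubharmonic, equals $\frac14|z|^2$ on $B_R$, and satisfies $|\psi|\lesssim R^2\ell$. By \eqref{eq:K}, $K(R)\lesssim R^2\log R$, and Theorem~\ref{thm:main} applies with $\theta=0$.
\end{proof}

For Theorem~\ref{thm:CY}, we need the following results.

\begin{proposition}[\cite{DS1, DS2}]\label{prop:DS}
Let $(M,\omega)$ be as in Theorem~\ref{thm:CY}, with $\omega=dd^c\varphi_0$.
\begin{enumerate}
\item[(a)] The holomorphic functions of polynomial growth on $M$ form a finitely generated ring, and generators $z_1,\dots,z_N$ embed $M$ as a smooth affine variety in $\bbC^N$.
\item[(b)] This ring has a subspace $V$, of finite dimension $m$, with the following property. Every sequence $R_i\to\infty$ has a subsequence along which the pointed spaces $(M,R_i^{-2}\omega)$ converge to a cone, and suitable bases of $V$, viewed as maps $M\to\bbC^m$, converge locally uniformly to a proper embedding of this cone.
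\item[(c)] There are constants $c,p_0>0$ such that, for every large $S$, there are a positive integer $p\le p_0$ and a holomorphic function $s$ on $M$ with
\[
  c\le|s|^2e^{-p\varphi_0/S^2}\le1\quad\text{on }B_{cS}.
\]
\end{enumerate}
\end{proposition}

Parts (a) and (b) are proved in \cite[Theorem~1.4 and \S3.4]{DS2}. Part (c) is the partial $C^0$ estimate of \cite{DS1}, applied to the trivial line bundle with the metric $e^{-\varphi_0/S^2}$; see \cite[\S3]{LS} for complete manifolds. In \cite{DS2}, the space is taken to be a limit of compact polarized manifolds. That assumption serves to provide H\"ormander's estimate for a line bundle with curvature proportional to $\omega$, which in our case holds on $M$ itself. The theory is used in the $dd^c$-exact setting in \cite{Sz2}, for instance.

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Embed $M$ as in (a) and take $\theta=0$. Since the $z_i$ have polynomial growth, $T(R)\lesssim\log R$.

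We claim that there is a constant $C_1$ such that, for every large $R$, there are $t\in[2,C_1]$ and a map $F\colon M\to\bbC^m$ with components in $V$ satisfying
\[
  |F|\le1\ \text{ on }B_R,\qquad |F|\ge e\ \text{ on }\{r=tR\}.
\]
If not, there is a sequence $R_i\to\infty$ such that no $t\in[2,i]$ works for $R_i$. Pass to a subsequence as in (b), and multiply all the maps by one constant, so that the limit has modulus less than $1$ on the closed unit ball of the cone. The limit is proper, so its modulus exceeds $e$ on the sphere of some radius $t\ge2$. This $t$ works for all large $i$, which is a contradiction.

With $F$ as in the claim, the function $u=\log(1+|F|^2)-1$ is smooth and plurisubharmonic. It satisfies $u\le-\frac14$ on $B_R$ and $u\ge1$ on $\{r=tR\}$. The components of $F$ are bounded by $1$ on $B_1$, so they lie in a bounded subset of $V$, which consists of polynomials in $z$. Hence $|u|\lesssim\ell$.

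Next, apply (c) with $S=2C_1R/c$. The function $\varphi=\varphi_0-p^{-1}S^2\log|s|^2$ satisfies $dd^c\varphi=\omega$ and $|\varphi|\le C_2R^2$ on $B_{2C_1R}$, for some constant $C_2\ge1$. Define
\[
  \psi=\begin{cases}\rmax(\varphi,\,8C_2R^2u)&\text{on }B_{tR},\\ 8C_2R^2u&\text{on }M\setminus B_{tR}.\end{cases}
\]
The two expressions agree near $\{r=tR\}$, so $\psi$ is smooth and plurisubharmonic. It equals $\varphi$ on $B_R$, and $|\psi|\lesssim R^2\ell$. By \eqref{eq:K}, $K(R)\lesssim R^2\log R$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
For large $R$, the number $T=T(R)$ is comparable to $R^{2/\beta}$, so $T\lesssim R^2$. With $\rho$ and $C_0$ as in Lemma~\ref{lem:X}, we have $\rho\le C_0T$ on $B_R$, and $|\varphi|\lesssim R^2$ on $\{\rho\le4C_0T\}$. Put
\[
  \psi'=\frac{cR^2}{T}(\rho-2C_0T).
\]
If the constant $c$ is large enough, then $\theta+dd^c\psi'\ge0$ on $M$, while $\psi'\le\varphi-1$ on $B_R$ and $\psi'\ge\varphi+1$ on $\{3C_0T\le\rho\le4C_0T\}$. Let $\psi$ be $\rmax(\varphi,\psi')$ on $\{\rho\le4C_0T\}$ and $\psi'$ elsewhere. Then \eqref{eq:psi} holds with $K\lesssim R^2$.
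\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HK}]
A multiple of the moment map is a global K\"ahler potential for each of the rotated complex structures \cite{HKLR}. Hyperk\"ahler metrics are Ricci-flat, so Theorem~\ref{thm:CY} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Let $K_j=1+\sup_{B_{2^j}}|\varphi|$ and $\varphi_j=\rmax(\varphi,-K_j)$. The function $\varphi_j$ is constant near $X\setminus M$, so it extends smoothly to $X$. Since $\varphi$ is bounded above, $\osc\varphi_j\lesssim K_j$. By \eqref{eq:rmax}, the form $\omega_j=\omega_X+dd^c\varphi_j$ is K\"ahler, and it equals $\omega$ on $B_{2^j}$. Theorem~\ref{thm:eig} gives $\lambda_*(\omega_j)^{-1}\lesssim K_j$.

We may thus apply Proposition~\ref{prop:approx} with $\omega_{j,\delta}=\omega_j$. By \eqref{eq:approx}, every finite dimensional subspace of $\cH^k(M,\omega)$ injects into $H^k(X)$. This proves the first statement.

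The volume of $B_{2^j}$ is at most that of $(X,\omega_j)$, which does not depend on $j$. So $(M,\omega)$ has finite volume. Also, $X\setminus M$ has measure zero, because $\varphi$, extended by $-\infty$, is quasi-plurisubharmonic and hence integrable.

If $\omega\ge c\,\omega_X$, then smooth forms on $X$ are bounded on $(M,\omega)$, and therefore square integrable. By completeness, the differential of such a form is orthogonal to $\cH^k(M,\omega)$, so the map $H^k(X)\to\cH^k(M,\omega)$ is well defined. If a closed form $a$ has zero projection, then it is an $L^2$ limit of differentials of compactly supported forms. It follows that $\int_Xa\wedge b=0$ for every smooth closed form $b$ on $X$, and so $[a]=0$. The map is thus injective, and it is an isomorphism by the first statement.
\end{proof}

\section{Some examples}\label{sec:examples}

We begin with two cases in which Theorem~\ref{thm:main} can be checked independently. If $n=1$, then square integrability and harmonicity of $1$-forms are conformally invariant, and an $L^2$ harmonic $1$-form extends across the punctures. So $\cH^1(M)\cong H^1(X)=W_1H^1(M)$, as the theorem asserts.

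Next, consider the quadric $\{z_0^2+\dots+z_n^2=1\}$, which is diffeomorphic to $T^*S^n$. The map $H^n_c\to H^n$ is multiplication by the Euler number of $S^n$, up to sign. So the Hodge cohomology is one dimensional for even $n$ and zero for odd $n$. Here the Euclidean metric is asymptotically conical, and the answer agrees with \cite{HHM}.

The results are new when the geometry at infinity is singular.

\begin{example}
Let $M=\{z_0^{a_0}+\dots+z_n^{a_n}=1\}\subset\bbC^{n+1}$, with $a_i\ge2$. If one exponent is larger than all the others, then the Euclidean rescalings of $M$ converge to a hyperplane with multiplicity, so the metric has no smooth conical model of multiplicity one. The Hodge numbers of $W_nH^n(M)$ were computed by Steenbrink \cite{Steenbrink}. With Theorem~\ref{thm:euclid}, they show that the space of $L^2$ harmonic forms of type $(n-q,q)$ has dimension
\[
  \#\Big\{(k_0,\dots,k_n)\in\mathbb Z^{n+1}\ :\ 0<k_i<a_i,\quad q<\sum_i\frac{k_i}{a_i}<q+1\Big\}.
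\]
For $n\ge3$ we have $H^2(M)=0$. By Theorem~\ref{thm:CY}, every complete Calabi--Yau metric of maximal volume growth on $M$ has Hodge cohomology of the same total dimension. For $z_0^2+z_1^2+z_2^2+z_3^m=1$, this dimension is $m-1$ if $m$ is odd and $m-2$ if $m$ is even.
\end{example}

\begin{example}
Let $M$ be the complement of a smooth anticanonical divisor in a Fano manifold of dimension $n\ge2$. The $dd^c$-exact Calabi--Yau metric of Tian and Yau \cite{TY} has a potential comparable to $\ell^{1+1/n}$ near infinity, and $r^2$ is comparable to the same function; see \cite[\S3]{HSVZ}. Its volume growth is far from maximal, but Corollary~\ref{cor:power} applies with $\beta=1+1/n$.
\end{example}

\begin{example}
The Taub--NUT metric is a complete, $dd^c$-exact Calabi--Yau metric on $\bbC^2$ \cite{LeBrun}. It carries a nonzero $L^2$ harmonic $2$-form \cite{Hitchin, HHM}, although $H^2(\bbC^2)=0$. So some hypothesis such as \eqref{eq:series} is necessary in Theorem~\ref{thm:main}. For this metric, the coordinates of $\bbC^2$ grow exponentially with the distance.
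\end{example}

\begin{example}
Let $X$ be a projective manifold with a K\"ahler form $\omega_X$, and let $D$ be any proper algebraic subset, with arbitrary singularities. Write $D$ as the common zero set of sections $s_j$ of a Hermitian line bundle, scaled so that $u=-\log\sum|s_j|^2\ge1$. For small $\epsilon>0$,
\[
  \omega=\omega_X-\epsilon\,dd^c\log u\ \ge\ \tfrac12\omega_X+\epsilon\,d\log u\wedge d^c\log u .
\]
So $\omega$ is complete on $X\setminus D$, and $\log u\lesssim1+r$. Theorem~\ref{thm:cusp} gives $\cH^k(X\setminus D,\omega)\cong H^k(X)$. When $D$ is a smooth divisor, this is the classical result for the Poincar\'e metric.
\end{example}

\begin{remark}
The dimension of the Hodge cohomology is a quasi-isometry invariant, so our computations extend to all Riemannian metrics quasi-isometric to the ones considered. On the other hand, we used the assumption that $M$ is affine to keep the rescaled classes in Proposition~\ref{prop:close} inside a compact subset of the K\"ahler cone. If $M$ contains compact curves, as a crepant resolution may, then these classes approach the boundary of the cone. Our argument does not treat that case, unless the metric is also K\"ahler for another complex structure that is affine, as in Corollary~\ref{cor:HK}.
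\end{remark}

\end{document}
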